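\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title{Stable transitivity of time-one maps of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
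We prove that, in every dimension and for every $r>1$, the time-one map of a transitive Anosov flow is $C^r$-stably transitive if and only if its strong stable and strong unstable bundles are not jointly integrable. In particular, every $C^r$-small perturbation of the time-one map of a geodesic flow in negative curvature is topologically mixing, and none of them is Axiom~A.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

A diffeomorphism is \emph{$C^r$-stably transitive} if it has a $C^r$-neighbourhood in which every diffeomorphism has a dense forward orbit. Transitive Anosov diffeomorphisms have this property because they are structurally stable. The next case to consider is the time-one map of a transitive Anosov flow. It is partially hyperbolic, with a splitting
\[
TM=E^s\oplus E^c\oplus E^u,
\]
and it acts isometrically on the flow direction $E^c$. A perturbation may contract or expand this direction, and may thus create an attractor.

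Two old questions concern this possibility. Palis and Pugh \cite{PP} asked whether the time-one map of an Anosov flow can be approximated by Axiom~A diffeomorphisms. Bonatti and D\'iaz \cite{BD} showed that, for a transitive flow, it can be approximated by stably transitive diffeomorphisms, which left the question of whether the time-one map is itself stably transitive. The basic test case is the geodesic flow of a hyperbolic surface.

\subsection{Dynamics of the strong foliations}

Let $\cW^s$ and $\cW^u$ be the foliations tangent to $E^s$ and $E^u$. Such a foliation is \emph{minimal} if all its leaves are dense. It is \emph{dynamically minimal} if $M$ is the only nonempty compact invariant set which is a union of leaves. Minimality of either foliation implies topological mixing. The bundles $E^s$ and $E^u$ are \emph{jointly integrable} if $E^s\oplus E^u$ is tangent to a continuous foliation with $C^1$ leaves.

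For a transitive Anosov flow whose strong bundles are not jointly integrable, both strong foliations are minimal \cite[Theorem 1.8]{Pl}. After a perturbation, continuity only shows that the leaves are $\delta$-dense for some small $\delta$. The usual way to reach smaller scales is to use orbits which expand or contract the center \cite{BD,BDU,PuSa}. Near a time-one map such orbits need not exist, and when they do their rate can be arbitrarily small.

\subsection{Main result}

Throughout, $M$ is a closed connected manifold.

\begin{theoalph}\label{thA}
Let $(X^t)$ be a smooth transitive Anosov flow on $M$ and let $1<r\le\infty$. Exactly one of the following holds:
\begin{enumerate}
\item $E^s$ and $E^u$ are jointly integrable, and $X^1$ is a $C^\infty$-limit of diffeomorphisms which are not transitive;
\item every diffeomorphism $f$ in a $C^r$-neighbourhood of $X^1$ is topologically mixing. Moreover, one strong foliation of $f$ is minimal and the other is dynamically minimal.
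\end{enumerate}
\end{theoalph}

Neither the flow nor the perturbation is assumed to preserve a volume. There is no genericity, pinching or dimension hypothesis.

\begin{corollary}\label{cor}
Let $r>1$. The time-one map of a smooth transitive Anosov flow whose strong bundles are not jointly integrable is $C^r$-stably transitive, and it is not a $C^r$-limit of Axiom~A diffeomorphisms. This applies to every contact Anosov flow, hence to the geodesic flow of every closed negatively curved manifold.
\end{corollary}

\begin{remark}
In case (2) every $u$-Gibbs measure of $f$ has full support, since its support is invariant and $\cW^u$-saturated. We do not prove that this measure is unique, nor that both strong foliations are minimal. The $C^1$ topology is not covered; see Section~\ref{s.shi}.
\end{remark}

\subsection{Related works and further results}

The closest result is due to Tsujii and Zhang \cite{TZ}. They consider a generic volume-preserving Anosov flow in dimension three, and perturbations of its time-one map which are small in the $C^s$ topology for a large $s$. They obtain topological mixing and a unique physical measure. This gave the first stably transitive time-one maps, and a negative answer to the question of Palis and Pugh for those flows. Theorem~\ref{thA} does not recover their statistical conclusions. For the topological question, it removes the assumptions on dimension, volume and genericity, and it lowers the regularity to any $r>1$. To our knowledge, the case of geodesic flows and the case of dimension larger than three were open.

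For volume-preserving perturbations of volume-preserving flows, transitivity follows from stable ergodicity \cite{GPS,Wi,BPW}. Dolgopyat \cite{Do} described the physical measures along generic one-parameter deformations of the time-one map of the geodesic flow of a surface. In the opposite direction, Bonatti and Guelman \cite{BG} built Axiom~A diffeomorphisms which are derived from Anosov flows.

Our proof uses only three properties of the unperturbed map. Let $0<\alpha\le1$ and let $f_0$ be a $C^{1+\alpha}$ partially hyperbolic diffeomorphism. We assume:
\begin{itemize}
\item[(H1)] $E^c$ is one-dimensional, oriented and tangent to a $C^1$ foliation, and $\|Df_0|_{E^c}\|\equiv1$ for some H\"older continuous Riemannian metric;
\item[(H2)] $\cW^s$ and $\cW^u$ are minimal;
\item[(H3)] $E^s$ and $E^u$ are not jointly integrable.
\end{itemize}
Let $\cU(B,\eta)$ be the set of diffeomorphisms $f$ with $\|f\|_{C^{1+\alpha}}\le B$ and $d_{C^1}(f,f_0)<\eta$.

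\begin{theoalph}\label{thB}
Assume that $f_0$ satisfies \emph{(H1)--(H3)}. For every $B$ there is $\eta>0$ such that, for every $f\in\cU(B,\eta)$, one strong foliation of $f$ is minimal and the other is dynamically minimal.
\end{theoalph}

\subsection{Ingredients of the proof}

The main idea comes from the work of Alvarez, Leguil, Obata and Santiago \cite{ALOS} on $u$-Gibbs measures. That paper adapts to low regularity the exponential drift of \cite{BQ} and the $Y$-configurations of \cite{EM}. A twisted $su$-quadrilateral displaces one unstable leaf from another along the center, and forward iteration erases the stable offset between them. The displacement is adjusted to a prescribed size, and a transverse measure is shown to be invariant under it.

We apply this scheme to a single unstable leaf instead of a measure. The leaf leaves a trace on a short center segment, which we call a \emph{comb}. We adjust the displacement to be exactly the length of the comb, so that two copies of the comb are placed end to end. Repeating this gives a rate of minimality which is uniform in $f$, for as long as the center stays nearly neutral.

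To state this, let $T(f)\in\{1,2,\dots,\infty\}$ be the first time $n$ at which $\big|\log\|Df^n|_{E^c(x)}\|\big|>1+\log n$ for some $x$. The metric is the one fixed in Section~\ref{s.prelim}.

\begin{theoalph}[Effective density]\label{thC}
Assume that $f_0$ satisfies \emph{(H1)--(H3)}. For every $B$ there are $\delta_0,K_1,\eta>0$ and an integer $H_0$ with the following property. Put
\[
H(\delta)=H_0+\lceil K_1\log^2(1/\delta)\rceil .
\]
If $f\in\cU(B,\eta)$, $\delta\le\delta_0$ and $H(\delta)<T(f)$, then the image under $f^{H(\delta)}$ of every unstable disc of radius $1$ is $\delta$-dense in $M$.
\end{theoalph}

When $T(f)$ is finite, Theorem~\ref{thC} lets us steer every unstable disc to an orbit segment which expands the center, possibly after replacing $f$ by $f^{-1}$. This produces the property called SH by Pujals and Sambarino \cite{PuSa}, and we then conclude along their lines.

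Two other antecedents should be mentioned. Proposition~\ref{p.join} is a uniform form of the three-legged accessibility of \cite{RU}, and it is close to the $s$-transversality of Avila, Crovisier and Wilkinson \cite{ACW}. They showed that $s$-transversality and SH force an unstable lamination to contain a center-unstable disc. In \S\ref{ss.dynmin} we prove the case of that statement which we need, using combs.

\subsection{Organization of the paper}

Section~\ref{s.prelim} collects classical facts and Section~\ref{s.heur} outlines the argument. Section~\ref{s.joint} turns non-integrability into a robust property and reduces Theorem~\ref{thA} to Theorem~\ref{thB}. Section~\ref{s.combs} contains the doubling of combs. Theorem~\ref{thC} is proved in Section~\ref{s.dense} and Theorem~\ref{thB} in Section~\ref{s.end}. Section~\ref{s.shi} shows that the H\"older bound in Theorem~\ref{thB} is necessary.

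\section{Partially hyperbolic diffeomorphisms with almost isometric center}\label{s.prelim}

\subsection{Definitions}

A diffeomorphism is \emph{partially hyperbolic} if it has a continuous invariant dominated splitting $E^s\oplus E^c\oplus E^u$, where $E^s\ne0$ is uniformly contracted and $E^u\neq0$ is uniformly expanded. We fix $f_0$ satisfying (H1)--(H3) and a bound $B$, and we let $f\in\cU(B,\eta)$.

Choose a H\"older metric which is adapted to $f_0$ on $E^s$ and $E^u$, and for which $\|Df_0|_{E^c}\|\equiv1$. There is $\lambda>1$ such that, for $\eta$ small, $f$ is partially hyperbolic with oriented center and
\[
\|Df|_{E^s}\|\le\lambda^{-1},\qquad \|Df^{-1}|_{E^u}\|\le\lambda^{-1}.
\]
Since the center foliation of $f_0$ is $C^1$, the map $f$ is dynamically coherent \cite[\S7]{HPS}, \cite{PS}. That is, it has invariant foliations $\cW^c$, $\cW^{cs}$ and $\cW^{cu}$, with $\cW^{cs}$ subfoliated by $\cW^c$ and $\cW^s$, and $\cW^{cu}$ by $\cW^c$ and $\cW^u$. Strong leaves depend continuously on the point and on $f$, on compact parts.

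We write $\cW^*_t(x)$ for the closed ball of radius $t$ in the leaf of $x$, and $\cW^*_t(A)=\bigcup_{x\in A}\cW^*_t(x)$ for a set $A$. A \emph{center segment} is a nondegenerate compact arc $I$ in a center leaf, and $|I|$ is its length. Put
\[
\varphi=\log\|Df|_{E^c}\|,\qquad S_n\varphi=\sum_{k=0}^{n-1}\varphi\circ f^k,\qquad g(n)=\max_{k\le n}\max_{x\in M}|S_k\varphi(x)| .
\]
The function $g$ is nondecreasing and subadditive. It satisfies $g(n)\le\eps n$, where $\eps=\max|\varphi|$ tends to $0$ with $\eta$. The time $T=T(f)$ is the first $n$ with $g(n)>1+\log n$. In particular $T>1/\eps$.

The letter $C$ denotes constants which depend only on $f_0$, $\alpha$ and $B$. The other constants are chosen in the order $R$, $\theta$, $K$, $\delta_*$, $\delta_1$, $\delta_0$, $H_0$, and finally $\eta$. All hypotheses are preserved when $f_0$ and $f$ are replaced by their inverses, and $g$ is unchanged. We choose $\eta$ so that our statements hold for both $f$ and $f^{-1}$.

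\subsection{Local product structure}

The following is a consequence of coherence and uniform transversality.

\begin{lemma}\label{l.lps}
There are $r_0>0$ and $C_0\geq1$, with $C_0r_0<1$, such that the following holds for $\eta$ small. If $d(x,y)\le r_0$, there is a unique pair $(a,y')$ with
\[
a\in\cW^c_{C_0r_0}(x),\qquad y'\in\cW^s_{C_0r_0}(a)\cap\cW^u_{C_0r_0}(y).
\]
The three leaf distances involved are at most $C_0d(x,y)$. The pair depends continuously on $(x,y)$, and it converges uniformly to the pair for $f_0$ as $f\to f_0$. The same holds with $s$ and $u$ exchanged.
\end{lemma}

Let $\Delta_f(x,y)$ be the signed length of the center arc from $x$ to $a$. It vanishes exactly when the local unstable leaf of $y$ meets the local stable leaf of $x$.

\subsection{Regularity of holonomies and distortion}

Let $R\ge2$ be the constant of Proposition~\ref{p.join}, whose proof does not use this subsection. The invariant bundles and the strong foliations are H\"older continuous, uniformly on $\cU(B,\eta)$; see \cite{BP,PSW}. Thus there are $\theta\in(0,1]$ and $\delta_*>0$ such that:
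\begin{itemize}
\item[(R1)] $|\varphi(x)-\varphi(y)|\le Cd(x,y)^\theta$ for all $x,y$;
\item[(R2)] if $d(x,x')\le\sigma\le\delta_*$ and $y\in\cW^u_{3R}(x)$, then some $y'\in\cW^u_{4R}(x')$ satisfies $d(y,y')\le C\sigma^\theta$.
\end{itemize}
For a center segment $I$ and $x,y\in I$ we have
\begin{gather}
e^{-g(n)}|I|\le|f^nI|\le e^{g(n)}|I|,\label{e.length}\\
|S_n\varphi(x)-S_n\varphi(y)|\le C\sum_{k<n}|f^kI|^\theta.\label{e.dist}
\end{gather}

\begin{lemma}\label{l.hol}
For $\delta_*$ and $\eta$ small, the following holds.
\begin{enumerate}
\item If $y\in\cW^u_{3R}(x)$, then $\sum_{k\ge1}|\varphi(f^{-k}x)-\varphi(f^{-k}y)|\le10^{-3}$. If $y\in\cW^s_{3R}(x)$, then $\sum_{k\ge0}|\varphi(f^{k}x)-\varphi(f^{k}y)|\le10^{-3}$.
\item Let $I\ni x$ be a center segment with $|I|\le\delta_*$, and let $y\in\cW^u_t(x)$ with $t\le 2R$. The unstable holonomy $h$ with $h(x)=y$ carries $I$ onto a center segment. It preserves the orientation, it moves points by at most $t+1$ along $\cW^u$, and it changes the length of every subsegment by a factor between $1.01^{-1}$ and $1.01$. The same holds for stable holonomies.
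\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the $k$-th term is at most $\min\{2\eps,C(3R\lambda^{-k})^\theta\}$. The sum therefore tends to $0$ with $\eps$.

In (2), the map $h$ is a composition of a bounded number of local holonomies inside $\cW^{cu}(x)$. Only the bound on lengths needs a proof. Let $J\subset I$ have length $l$, let $l\to0$, and put $k=\lceil2\log(1/l)/\log\lambda\rceil$. For $\eps$ small we have $e^{\eps k}\le l^{-1/8}$, so $l^{9/8}\le|f^{-k}J|\le l^{7/8}$. The arc $f^{-k}h(J)$ is pointwise within $3Rl^2$ of $f^{-k}J$. Short center arcs are almost straight, so the ratio of the lengths of these two arcs tends to $1$.

It follows that $f^{-i}J$ and $f^{-i}h(J)$ have length at most $2l^{3/4}$ for $0\le i\le k$. By \eqref{e.dist}, the distortion of $f^{-k}$ on $J$ and on $h(J)$ tends to $0$. Item (1) now gives $\big|\log(|h(J)|/|J|)\big|\le10^{-3}+o(1)$, uniformly in $J$. We conclude by subdivision.
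\end{proof}

\section{Heuristics of the proof}\label{s.heur}

This section is only a guide, and nothing in it is used later.

\subsection*{Part 1: doubling}
Suppose first that $f$ is an isometry along the center. Let $I$ be a center segment of length $w$. Assume that an unstable leaf passes very close to a set of points of $I$ whose gaps are at most $\mu$.

Slide $I$ along unstable leaves in two different ways. The two copies have asymptotic pasts, and they form the arms of a $Y$. We bring them near the two unstable sides of a fixed twisted quadrilateral. As they move along these sides, one copy drifts past the other in the center direction. At some moment, the top of the first copy and the bottom of the second lie on the same stable leaf.

After $O(\log(1/\mu))$ iterates the stable offset is negligible. We then have a segment of length $2w$ whose gaps are still $\mu$. Starting from $w=\mu=\delta$, about $\log(1/\delta)$ doublings are needed. This explains the time $\log^2(1/\delta)$ in Theorem~\ref{thC}. Only one quadrilateral is used, and it has a fixed size, so it survives perturbation.

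\subsection*{Part 2: the stopping time}
In general, Part 1 works as long as the center derivative grows slowly, that is, before the time $T$. If $T=\infty$, both foliations are minimal.

Otherwise, up to inverting $f$, some orbit segment of length $T$ expands the center by a factor of order $T$. By H\"older continuity, every orbit which starts $T^{-C}$-close to it in the center-stable direction does the same. Part 1 steers any unstable disc to that neighbourhood in time $O(\log^2T)$, and the steering loses only a factor $O(\log^2T)$ along the center. Alternating the two phases gives a uniformly expanding orbit in every unstable disc.

\section{Joint integrability and twisted quadrilaterals}\label{s.joint}

\subsection{Joining unstable leaves}

We use the following classical criterion \cite[Lemma 5]{Di}, \cite{Pl}. If there is $t>0$ such that $\Delta_{f_0}(x',y)=0$ for all $x\in M$, $y\in\cW^s_t(x)$ and $x'\in\cW^u_t(x)$, then $E^s$ and $E^u$ are jointly integrable.

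\begin{prop}\label{p.join}
There is $R\ge2$ such that, for $\eta$ small and all $a,b\in M$, there are $p\in\cW^u_R(a)$ and $q\in\cW^u_R(b)$ with $q\in\cW^s_1(p)$.
\end{prop}

\begin{proof}
Let $t=r_0/10$. By (H3), the map $f_0$ has a twisted quadrilateral: there are $x$, $y\in\cW^s_t(x)$ and $x'\in\cW^u_t(x)$ with $\Delta_{f_0}(x',y)\ne0$. We may assume that this number is positive, the other case being symmetric.

We have $\Delta_{f_0}(x,y)=0$. Let $\tilde y$ lie slightly below $y$ on its center leaf. Stable holonomy preserves the orientation, so
\[
\Delta_{f_0}(x,\tilde y)<0<\Delta_{f_0}(x',\tilde y).
\]
These inequalities are open. Hence there is $\tau\in(0,t)$ with the following property for $\eta$ small. If $d(p_0,x)\le\tau$ and $d(q_0,\tilde y)\le\tau$, then $\Delta_f(\cdot,q_0)$ takes both signs on the connected set $\cW^u_{2t}(p_0)$. It therefore vanishes at some point $p$ of this set, and then $\cW^s_1(p)$ meets $\cW^u_1(q_0)$ at a point $q$.

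By (H2) and compactness, there is $R'\geq1$ such that all unstable discs of $f_0$ of radius $R'$ are $\tau/2$-dense. Those of $f$ are then $\tau$-dense for $\eta$ small. So we can take $p_0\in\cW^u_{R'}(a)$ and $q_0\in\cW^u_{R'}(b)$, and $R=R'+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thA} assuming Theorem~\ref{thB}}

Let $X$ be the vector field of the flow.

Suppose that the strong bundles are not jointly integrable. The map $X^1$ satisfies (H1) for a metric with $\|X\|\equiv1$. It satisfies (H2) by \cite[Theorem 1.8]{Pl}: a transitive Anosov flow either has minimal strong foliations or is a suspension with constant return time, and in the latter case it is jointly integrable. Take $\alpha=\min\{r-1,1\}$ and $B>\|X^1\|_{C^{1+\alpha}}$. Then $\cU(B,\eta)$ contains a $C^r$-neighbourhood of $X^1$, and Theorem~\ref{thB} applies on it.

If $\cW^u$ is minimal, then by compactness all sufficiently large unstable discs meet a given open set. The iterate $f^nU$ of an open set $U$ contains such a disc for every large $n$. Hence $f$ is topologically mixing. The same holds if $\cW^s$ is minimal. This proves (2).

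Suppose now that the bundles are jointly integrable. The argument is essentially that of \cite[\S3]{Pl}. The flow preserves the foliation tangent to $E^s\oplus E^u$. The flow time from a fixed plaque is thus a continuous local function $\tau$ with $\tau\circ X^t=\tau+t$, and two such functions differ by a locally constant function. On the universal cover they extend to a function $\tau$ with $\tau\circ\gamma=\tau+\xi(\gamma)$ for every $\gamma\in\pi_1(M)$, where $\xi\in H^1(M,\R)$.

Choose a closed $1$-form $\beta$, as $C^\infty$-small as we wish, such that $\xi+[\beta]$ takes values in $k^{-1}\Z$ for some integer $k\geq1$. Let $\tau_\beta$ be a primitive of $\beta$ on the cover. Then $k(\tau+\tau_\beta)$ defines a continuous map $P\colon M\to\R/\Z$. The flow $(Y^t)$ of $X/(1+\beta(X))$ satisfies $P\circ Y^t=P+kt$. So $P$ is nonconstant and $Y^1$-invariant, and $Y^1$ is not transitive. Since $Y^1\to X^1$ as $\beta\to0$, this proves (1). Clearly (1) and (2) exclude each other. \qed

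\begin{proof}[Proof of Corollary~\ref{cor}]
A transitive Axiom~A diffeomorphism is Anosov. If a diffeomorphism $f$ close to $X^1$ were Anosov, then $E^c$ would be uniformly contracted or uniformly expanded, because dominated splittings are nested. But $f$ has an invariant circle tangent to $E^c$, the continuation of a periodic orbit of the flow \cite{HPS}. This is a contradiction.

A contact Anosov flow preserves a volume, so it is transitive. Its bundle $E^s\oplus E^u$ is the contact distribution, which is not integrable.
\end{proof}

\section{Combs and $Y$-configurations}\label{s.combs}

\subsection{Combs}

\begin{defi}
A point $y$ is \emph{$(\mu,\sigma)$-covered} by a set $\Gamma$ if there is $a\in\cW^c_\mu(y)$ such that $\cW^s_\sigma(a)$ meets $\Gamma$. Let $0<\nu\le1$. A center segment $I$ of length $w$ is a \emph{$\nu$-comb} of $\Gamma$ if all its points are $\big(\nu w,(\nu w)^{2/\theta}\big)$-covered by $\Gamma$.
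\end{defi}

A center segment which meets $\Gamma$ is a $1$-comb of $\Gamma$. We write $\Gamma^+=\cW^u_{5R}(\Gamma)$, and we fix
\[
K=\frac4{\theta\log\lambda}.
\]
We take $\eta$ so small that $\eps\le10^{-5}/K$. In the next two statements, $\delta_1\le\delta_*/10$ is a sufficiently small constant.

The stable offset in a comb is much smaller than its gaps. This is what allows us to move a comb along unstable leaves.

\begin{lemma}[Sliding]\label{l.slide}
Let $\mu\le\delta_1$. If $y$ is $(\mu,\mu^{2/\theta})$-covered by $\Gamma$, then every $y'\in\cW^u_{2R}(y)$ is $(1.02\mu,1)$-covered by $\Gamma^+$.
\end{lemma}

\begin{proof}
Take $a\in\cW^c_\mu(y)$ and $p\in\Gamma$ with $d(p,a)\le\mu^{2/\theta}$. By Lemma~\ref{l.hol}, the unstable holonomy from $y$ to $y'$ sends $a$ to a point $a'\in\cW^c_{1.01\mu}(y')\cap\cW^u_{3R}(a)$. By (R2), some $p'\in\cW^u_{4R}(p)$ satisfies $d(p',a')\le C\mu^2$. Lemma~\ref{l.lps} gives $a''\in\cW^c_{C\mu^2}(a')$ such that $\cW^s_1(a'')$ meets $\cW^u_1(p')\subset\Gamma^+$. Finally $C\mu^2\le0.01\mu$.
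\end{proof}

\subsection{Doubling along a $Y$-configuration}

\begin{prop}[Doubling]\label{p.double}
Let $I$ be a $\nu$-comb of $\Gamma$ of length $w\le\delta_1$, with $\nu\ge w^{100}$, and let $b\in I$. Put $m=\lceil K\log(1/(\nu w))\rceil$. Then there are a point $b'\in\cW^u_{R+1}(b)$ and a $\frac23\nu$-comb $I^+$ of $f^m(\Gamma^+)$ such that $f^mb'\in I^+$ and
\begin{equation}\label{e.double}
1.9\,Dw\le|I^+|\le2.1\,Dw,\qquad D:=e^{S_m\varphi(b')}\in[w^{1/100},w^{-1/100}].
\end{equation}
\end{prop}

\begin{proof}
Put $\mu=\nu w$.

\emph{The two arms.} Let $a^-$ and $a^+$ be the lower and upper endpoints of $I$. Proposition~\ref{p.join} gives
\[
p\in\cW^u_R(a^+),\qquad q\in\cW^u_R(a^-),\qquad q\in\cW^s_1(p).
\]
Let $I_1$ be the image of $I$ under the unstable holonomy which sends $a^+$ to $p$, and let $b'\in I_1$ be the image of $b$. Let $\tilde I_2$ be the image of $I$ under the unstable holonomy which sends $a^-$ to $q$. By Lemma~\ref{l.slide}, all points of $I_1$ and $\tilde I_2$ are $(1.02\mu,1)$-covered by $\Gamma^+$.

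\emph{Matching the endpoints.} Let $I_2$ be the image of $\tilde I_2$ under the stable holonomy which sends $q$ to $p$. By Lemma~\ref{l.hol}, its points are $(1.04\mu,4)$-covered by $\Gamma^+$. Holonomies preserve the orientation, so $p$ is the upper endpoint of $I_1$ and the lower endpoint of $I_2$. Thus $I'=I_1\cup I_2$ is a center segment with
\[
1.95\,w\le|I'|\le2.05\,w,
\]
and all its points are $(1.04\mu,4)$-covered by $\Gamma^+$.

\emph{Erasing the stable offset.} Since $\nu\ge w^{100}$, we have $m\le102K\log(1/w)$. Hence $e^{\eps m}\le w^{-1/100}$, which gives the bounds on $D$.

Extend $I'$ by $1.04\mu$ at both ends. The resulting segment $\hat I$ has length at most $5w$, and its first $m$ iterates have length at most $5w^{0.99}$. By \eqref{e.dist}, the oscillation of $S_m\varphi$ on $\hat I$ is at most $Cm(5w^{0.99})^\theta$. This is less than $0.01$ if $\delta_1$ is small. So $I^+=f^mI'$ satisfies \eqref{e.double}, and its points are $(1.06D\mu,\,4\lambda^{-m})$-covered by $f^m(\Gamma^+)$.

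Put $\mu^+=\frac23\nu|I^+|$. Then $\mu^+\ge1.26D\mu\ge\mu^{1.01}$. In particular $1.06D\mu\le\mu^+$ and
\[
4\lambda^{-m}\le4\mu^{4/\theta}\le(\mu^+)^{2/\theta}.
\]
So $I^+$ is a $\frac23\nu$-comb of $f^m(\Gamma^+)$.
\end{proof}

\section{The stopping time and effective density}\label{s.dense}

Say that $\cD(\delta,n)$ holds if $f^n(\cW^u_1(x))$ is $\delta$-dense for every $x\in M$. Since $f(\cW^u_1(x))\supset\cW^u_1(fx)$, the property $\cD(\delta,n)$ implies $\cD(\delta,n')$ for all $n'\ge n$.

\subsection{Hitting a stable leaf}

\begin{lemma}\label{l.hit}
Assume $\cD(\delta,n)$ with $\delta\le r_0$. Let $I$ be a center segment with
\[
3C_0\delta e^{g(n)}\le|I|\le\delta_1 .
\]
Then $f^n(\cW^u_3(I))$ meets $\cW^s_1(z)$ for every $z\in M$.
\end{lemma}

\begin{proof}
Let $c$ be the midpoint of $I$, and choose $y\in\cW^u_1(c)$ with $d(f^ny,z)\le\delta$. Let $I'\subset\cW^u_2(I)$ be the image of $I$ under the unstable holonomy from $c$ to $y$. By Lemma~\ref{l.hol} and \eqref{e.length}, $f^nI'$ contains $\cW^c_{C_0\delta}(f^ny)$. Lemma~\ref{l.lps}, with $s$ and $u$ exchanged, gives $a\in f^nI'$ and $z'\in\cW^u_1(a)\cap\cW^s_1(z)$. Then $f^{-n}z'\in\cW^u_1(I')\subset\cW^u_3(I)$.
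\end{proof}

\subsection{Proof of Theorem~\ref{thC}}

Put $K_1=1000K$. Choose $\delta_0$ so small that the inequalities below, which involve only $\delta$ and constants fixed earlier, hold for all $\delta\le\delta_0$.

By (H2) and compactness, there is $H_0$ such that $\cD(\delta_0^2,H_0)$ holds for $\eta$ small. We also take $\eta$ so small that $g(H_0)\le1$. If $H(\delta)<T$, subadditivity gives
\begin{equation}\label{e.gH}
g(H(\delta))\le2+\log\lceil K_1\log^2(1/\delta)\rceil\le\tfrac1{100}\log(1/\delta).
\end{equation}

The theorem holds for $\delta\in[\delta_0^2,\delta_0]$ by the choice of $H_0$. By induction, it is enough to consider $\delta<\delta_0^2$ with $H(\delta)<T$, and to deduce $\cD(\delta,H(\delta))$ from $\cD(\delta^{1/2},H(\delta^{1/2}))$. Put $\ell=\log(1/\delta)$ and $G=g(H(\delta))\le\ell/100$. Fix $x,z\in M$.

\subsubsection*{Step 1: a sequence of combs}
Put $t_0=\lceil\ell\rceil$, $b_0=f^{t_0}x$ and $\Gamma_0=\{b_0\}$. Let $I_0\ni b_0$ be a center segment of length $w_0=\delta^{10}$. It is a $1$-comb of $\Gamma_0$.

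Suppose that $I_j\ni b_j$ is a $\nu_j$-comb of $\Gamma_j$, where $\nu_j=(2/3)^j$. Let $w_j$ be its length. If $w_j\ge\delta^{2/5}$, we stop. Otherwise we apply Proposition~\ref{p.double}, which gives $m_j$, $b_j'$ and the next comb $I_{j+1}$, and we put
\[
b_{j+1}=f^{m_j}b_j',\qquad\Gamma_{j+1}=f^{m_j}(\Gamma_j^+),\qquad t_{j+1}=t_j+m_j .
\]
We claim that, at each stage $j\le25\ell$ which is reached,
\begin{equation}\label{e.wj}
t_j\le t_0+12K\ell j,\qquad \delta^{10}e^{-G}(3/2)^j\le w_j\le\delta^{10}e^{G}3^j .
\end{equation}

This is clear for $j=0$. Assume that it holds at stage $j-1$ and that we have not stopped. Then $\nu_{j-1}\ge(2/3)^{25\ell}\ge\delta^{11}\ge w_{j-1}^{100}$, so Proposition~\ref{p.double} does apply. Also $\nu_{j-1}w_{j-1}\ge\delta^{11}$, so $m_{j-1}\le12K\ell$. This proves the bound on $t_j$. In particular $t_j\le310K\ell^2\le H(\delta)$.

By \eqref{e.double}, the ratio $w_j/w_0$ lies between $1.9^je^{\Sigma}$ and $2.1^je^\Sigma$, where
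\[
\Sigma=\sum_{i<j}S_{m_i}\varphi(b_i').
\]
We compare $\Sigma$ with a sum along the backward orbit of $b_j$. For $i\le j$, let $e_i$ be the distance along $\cW^u$ between $f^{t_i-t_j}b_j$ and $b_i$. Then
\[
e_j=0,\qquad e_i\le R+1+\lambda^{-m_i}e_{i+1}.
\]
Since $\lambda^{-m_i}\le1/2$, we get $e_i\le2R+2\le3R$. By Lemma~\ref{l.hol}(1), the term $S_{m_i}\varphi(b_i')$ differs by at most $10^{-3}$ from $S_{m_i}\varphi(f^{t_i-t_j}b_j)$. Hence
\[
|\Sigma|\le g(t_j-t_0)+10^{-3}j\le G+10^{-3}j .
\]
This proves \eqref{e.wj}.

\subsubsection*{Step 2: the last comb}
The lower bound in \eqref{e.wj} shows that we stop at some stage $J\le25\ell$. The upper bound shows that $J\ge8\ell$. By \eqref{e.double}, $w_J\le2.1w_{J-1}^{0.99}$. Therefore
\[
\delta^{2/5}\le w_J\le\delta^{1/3},\qquad \nu_Jw_J\le(2/3)^{8\ell}\le\delta^3,\qquad t_J\le310K\ell^2 .
\]
Moreover $5R\sum_{j\le J}\lambda^{-t_j}\le5R\lambda^{-\ell}/(1-\lambda^{-1})\le1$. It follows that
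\begin{equation}\label{e.teeth}
\Gamma_J^+\subset f^{t_J}(\cW^u_1(x)).
\end{equation}

\subsubsection*{Step 3: moving the comb to the target}
Put $m=\lceil2\ell/\log\lambda\rceil$ and $n=H(\delta)-t_J-m$. Then
\[
n\ge H_0+680K\ell^2\ge H(\delta^{1/2}),
\]
so $\cD(\delta^{1/2},n)$ holds. We also have $3C_0\delta^{1/2}e^G\le\delta^{2/5}\le w_J$. Lemma~\ref{l.hit} thus gives $y\in\cW^u_3(I_J)$ with $f^ny\in\cW^s_1(f^{-m}z)$. In particular $d(f^{n+m}y,z)\le\lambda^{-m}\le\delta^2$.

By Lemma~\ref{l.slide}, the point $y$ is $(1.02\delta^3,1)$-covered by $\Gamma_J^+$. So there is $p\in\Gamma_J^+$ with
\[
d(f^{n+m}p,f^{n+m}y)\le1.02\,\delta^3e^G+\lambda^{-m}\le2\delta^2 .
\]
Hence $d(f^{n+m}p,z)\le\delta$. By \eqref{e.teeth}, the point $f^{n+m}p$ belongs to $f^{H(\delta)}(\cW^u_1(x))$. \qed

\section{Construction of expanding orbits: end of the proof}\label{s.end}

We now prove Theorem~\ref{thB}. If $T=\infty$, Theorem~\ref{thC} applies to every $\delta\le\delta_0$, for both $f$ and $f^{-1}$. Both strong foliations are then minimal.

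Assume from now on that $T<\infty$. Some point $x_*$ satisfies $|S_T\varphi(x_*)|>1+\log T$. Replacing $f$ by $f^{-1}$ and $x_*$ by $f^Tx_*$ if necessary, we may assume that
\begin{equation}\label{e.xstar}
S_T\varphi(x_*)>1+\log T .
\end{equation}
We show that $\cW^s$ is minimal and that $\cW^u$ is dynamically minimal.

\subsection{Choice of scales}

Since $T>1/\eps$, the time $T$ is as large as we wish when $\eta$ is small. Put
\[
\delta=T^{-10/\theta},\qquad\rho=\delta^{1/2},\qquad H=H(\delta),\qquad N=H+T .
\]
For $T$ large we have $\delta\le\delta_0$, $C_0\delta\le\rho\le\delta_1$ and $H<T$. So $\cD(\delta,H)$ holds by Theorem~\ref{thC}. The first inequality in \eqref{e.gH} gives
\begin{equation}\label{e.loss}
g(H)\le\tfrac12\log T,\qquad\text{and hence}\qquad 3C_0\delta e^{g(H)}\le\rho .
\end{equation}

By the definition of $T$ we have $g(T)\le2+\log T$, so $e^{g(N)}\le e^4T^2$. Let $I$ be a center segment with $|I|\le\rho$, and let $n\le N$. By \eqref{e.length} and \eqref{e.dist},
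\begin{equation}\label{e.block}
\operatorname*{osc}_I S_n\varphi\le CT\,(T^2|I|)^\theta\le CT^{-2}\Big(\frac{|I|}{\rho}\Big)^\theta\le10^{-2}\Big(\frac{|I|}{\rho}\Big)^\theta .
\end{equation}

\subsection{An expanding orbit in every unstable disc}

\begin{lemma}\label{l.SH}
For every $x\in M$ there is $y\in\cW^u_3(x)$ such that $S_N\varphi(f^{iN}y)\ge2$ for all $i\ge0$.
\end{lemma}

\begin{proof}
We first treat one block of length $N$. By $\cD(\delta,H)$ and Lemma~\ref{l.lps}, there are $y_0\in\cW^u_2(x)$ and $a\in\cW^c_{C_0\delta}(x_*)$ with $f^Hy_0\in\cW^s_1(a)$. Lemma~\ref{l.hol}(1) and \eqref{e.block} give
\[
S_T\varphi(f^Hy_0)\ge S_T\varphi(a)-10^{-3}\ge S_T\varphi(x_*)-0.02 .
\]
By \eqref{e.xstar} and \eqref{e.loss}, we get $S_N\varphi(y_0)\ge\frac12\log T\ge3$.

Repeating this, we find points $y_{i+1}\in\cW^u_2(f^Ny_i)$ with $S_N\varphi(y_{i+1})\ge3$. Since $\lambda^{-N}\le1/3$, the points $f^{-iN}y_i$ converge to some $y\in\cW^u_3(x)$, and $f^{(i+1)N}y\in\cW^u_3(f^Ny_i)$ for every $i$. By Lemma~\ref{l.hol}(1), $S_N\varphi(f^{iN}y)\ge3-10^{-3}$.
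\end{proof}

For such a point $y$, inequality \eqref{e.block} gives the following growth property:
\begin{equation}\label{e.grow}
f^{iN}y\in I\ \text{ and }\ |I|\le\rho\quad\Longrightarrow\quad|f^NI|\ge2|I| .
\end{equation}
Applying it to subsegments, we see that every center segment $I\ni y$ satisfies $|f^{iN}I|>\rho$ for all large $i$.

\subsection{Minimality of the stable foliation}

\begin{lemma}\label{l.cross}
Let $I$ be a center segment and $t>0$. There is $n\ge0$ such that $f^n(\cW^u_t(I))$ meets $\cW^s_1(z)$ for every $z\in M$.
\end{lemma}

\begin{proof}
Replacing $I$ by a subsegment of one of its iterates, we may assume that $t\ge7$ and $|I|\le\delta_1$. Take $x\in I$, and let $y$ be given by Lemma~\ref{l.SH}. Let $I'\subset\cW^u_4(I)$ be the image of $I$ under the unstable holonomy from $x$ to $y$. For $i$ large, $f^{iN}I'$ contains a segment $I''$ of length $\rho$, and
\[
\cW^u_3(I'')\subset f^{iN}(\cW^u_7(I)).
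\]
By \eqref{e.loss} and Lemma~\ref{l.hit}, the set $f^H(\cW^u_3(I''))$ meets every $\cW^s_1(z)$.
\end{proof}

Every nonempty open set $U$ contains a set of the form $\cW^u_t(I)$. Given $x\in M$, apply Lemma~\ref{l.cross} with $z=f^nx$. It shows that $U$ meets $\cW^s(x)$. Hence $\cW^s$ is minimal.

\subsection{Dynamical minimality of the unstable foliation}\label{ss.dynmin}

Let $\Lambda$ be a nonempty compact invariant set which is saturated by $\cW^u$. We first show that $\Lambda$ contains a center segment.

Fix $k\ge1$ and put $\nu=(2/3)^k$. A center segment of length $w_0$ through a point of $\Lambda$ is a $1$-comb of $\Lambda$, and $f^m(\Lambda^+)=\Lambda$ for all $m$. By \eqref{e.double}, one doubling turns a length $w$ into a length at most $2.1w^{0.99}$. So, if $w_0$ is small enough in terms of $k$, Proposition~\ref{p.double} can be applied $k$ times. We obtain a $\nu$-comb $I$ of $\Lambda$ whose length $w$ is as small as we wish.

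Take $x\in I$, and let $y$ be given by Lemma~\ref{l.SH}. Let $I'$ be the image of $I$ under the unstable holonomy from $x$ to $y$. By Lemma~\ref{l.slide}, its points are $(1.02\nu w,1)$-covered by $\Lambda$. Let $\hat I$ be $I'$ extended by $1.02\nu w$ at both ends, so that $|\hat I|\le4|I'|$.

Let $i$ be the last integer such that $|f^{jN}\hat I|\le\rho$ for all $0\le j\le i$. Taking $w$ small, we may assume that $i\ge k$. By \eqref{e.grow}, $|f^{jN}\hat I|\le2^{j-i}\rho$ for $j\le i$. Summing \eqref{e.block} over these blocks, we find that the oscillation of $S_{iN}\varphi$ on $\hat I$ is at most $10^{-2}/(1-2^{-\theta})$. Also $|f^{iN}\hat I|\ge\rho e^{-g(N)}$, by the choice of $i$. Thus $J_k=f^{iN}I'$ satisfies
\[
C^{-1}\rho e^{-g(N)}\le|J_k|\le\rho,
\]
and all its points are $\big(C(2/3)^k\rho,\ \lambda^{-kN}\big)$-covered by $\Lambda$. A subsequence of $(J_k)$ converges to a center segment $J\subset\Lambda$.

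Now $\cW^u_1(J)\subset\Lambda$. By Lemma~\ref{l.cross} and invariance, $\Lambda$ meets $\cW^s_1(z)$ for every $z$. Applying this to $f^{-n}z$ and iterating $n$ times, we get $d(z,\Lambda)\le\lambda^{-n}$ for all $n$. Hence $\Lambda=M$. This completes the proof of Theorem~\ref{thB}, and with it the proof of Theorem~\ref{thA}. \qed

\section{Remarks on Shi's perturbations}\label{s.shi}

Let $M$ be a compact quotient of the three-dimensional Heisenberg group. Let $f_0$ be an automorphism of $M$ which induces a hyperbolic automorphism of the base torus.

\begin{theorem}
The map $f_0$ is $C^r$-stably topologically mixing for every $r>1$.
\end{theorem}

\begin{proof}
The bundle $E^c$ is given by the center of the Lie algebra, on which $f_0$ acts by $\pm1$. This gives (H1). The strong foliations are the orbit foliations of two nilflows which project to minimal linear flows of the base. They are therefore minimal \cite{AGH}, which is (H2). The bracket of $E^s$ and $E^u$ spans $E^c$, which gives (H3). So Theorem~\ref{thB} applies.
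\end{proof}

Shi \cite{Shi} proved that these automorphisms are $C^1$-limits of smooth structurally stable diffeomorphisms with one attractor and one repeller. By Theorem~\ref{thB}, the $C^{1+\alpha}$ norms of his perturbations must tend to infinity, for every $\alpha>0$. Conversely, his examples show that Theorem~\ref{thB} is false without the bound $B$. For these maps, $C^r$-stable transitivity holds exactly when $r>1$.

\begin{thebibliography}{99}

\bibitem{ALOS} S. Alvarez, M. Leguil, D. Obata and B. Santiago. Rigidity of $U$-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$. arXiv preprint, 2022.

\bibitem{AGH} L. Auslander, L. Green and F. Hahn. \emph{Flows on homogeneous spaces}. Ann. of Math. Studies 53, Princeton University Press, 1963.

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson. Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms. arXiv preprint, 2025.

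\bibitem{BQ} Y. Benoist and J.-F. Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.}, 174:1111--1162, 2011.

\bibitem{BD} C. Bonatti and L. J. D\'iaz. Persistent nonhyperbolic transitive diffeomorphisms. \emph{Ann. of Math.}, 143:357--396, 1996.

\bibitem{BDU} C. Bonatti, L. J. D\'iaz and R. Ures. Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms. \emph{J. Inst. Math. Jussieu}, 1:513--541, 2002.

\bibitem{BG} C. Bonatti and N. Guelman. Axiom A diffeomorphisms derived from Anosov flows. \emph{J. Mod. Dyn.}, 4:1--63, 2010.

\bibitem{BP} M. Brin and Ya. Pesin. Partially hyperbolic dynamical systems. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 38:170--212, 1974.

\bibitem{BPW} K. Burns, C. Pugh and A. Wilkinson. Stable ergodicity and Anosov flows. \emph{Topology}, 39:149--159, 2000.

\bibitem{Di} Ph. Didier. Stability of accessibility. \emph{Ergodic Theory Dynam. Systems}, 23:1717--1731, 2003.

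\bibitem{Do} D. Dolgopyat. On differentiability of SRB states for partially hyperbolic systems. \emph{Invent. Math.}, 155:389--449, 2004.

\bibitem{EM} A. Eskin and M. Mirzakhani. Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space. \emph{Publ. Math. IH\'ES}, 127:95--324, 2018.

\bibitem{GPS} M. Grayson, C. Pugh and M. Shub. Stably ergodic diffeomorphisms. \emph{Ann. of Math.}, 140:295--329, 1994.

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub. \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{PP} J. Palis and C. Pugh. Fifty problems in dynamical systems. In \emph{Dynamical Systems, Warwick 1974}, Lecture Notes in Math. 468, pages 345--353. Springer, 1975.

\bibitem{Pl} J. Plante. Anosov flows. \emph{Amer. J. Math.}, 94:729--754, 1972.

\bibitem{PS} C. Pugh and M. Shub. Stably ergodic dynamical systems and partial hyperbolicity. \emph{J. Complexity}, 13:125--179, 1997.

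\bibitem{PSW} C. Pugh, M. Shub and A. Wilkinson. H\"older foliations. \emph{Duke Math. J.}, 86:517--546, 1997.

\bibitem{PuSa} E. Pujals and M. Sambarino. A sufficient condition for robustly minimal foliations. \emph{Ergodic Theory Dynam. Systems}, 26:281--289, 2006.

\bibitem{RU} J. Rodriguez Hertz and R. Ures. On the three-legged accessibility property. In \emph{New trends in one-dimensional dynamics}, Springer Proc. Math. Stat. 285, pages 239--248, 2019.

\bibitem{Shi} Y. Shi. Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps. \emph{C. R. Math. Acad. Sci. Paris}, 352:743--747, 2014.

\bibitem{TZ} M. Tsujii and Z. Zhang. Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow. arXiv:2604.18891, 2026.

\bibitem{Wi} A. Wilkinson. Stable ergodicity of the time-one map of a geodesic flow. \emph{Ergodic Theory Dynam. Systems}, 18:1545--1587, 1998.

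\end{thebibliography}

\end{document}
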